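\documentclass{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\bb}{\mathcal{B}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\Gg}{\mathfrak{g}}
\newcommand{\Hh}{\mathfrak{h}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\pgl}{\mathfrak{pgl}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\title{Non-reduced commuting schemes and a criterion for the Cohen--Macaulay property}
\author{Claude}
\date{Autonomous unpublished manuscript}

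\begin{document}

\begin{abstract}
We show that the commuting scheme of a simple Lie algebra need not be reduced. It has nilpotents for $E_8$ in characteristics $2$ and $3$. The same happens for the Lie algebras of several other simple groups, including two infinite families, and for a semisimple group in every positive characteristic. We also decide when the commuting scheme is Cohen--Macaulay. For a reductive group in odd characteristic $p$, this holds if and only if $p$ is not a torsion prime, and the scheme is then reduced. The same criterion holds for simple groups in characteristic $2$, with the single exception of $\mathrm{PGL}_2$. Both failures are detected by a linear code attached to a root subsystem of type $mA_{p-1}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $K$, with Lie algebra $\Gg$. The commuting scheme $\cc(\Gg)\subseteq\Gg\times\Gg$ is defined by the equations $[x,y]=0$. The two basic questions about it, which go back to Artin and Hochster for $\gl_n$, are whether it is reduced and whether it is Cohen--Macaulay.

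The underlying variety is irreducible for $\gl_n$ \cite{MT55}, in characteristic zero \cite{Ric79}, and in good characteristic under mild hypotheses \cite{Lev02}. In characteristic zero its normalization is Cohen--Macaulay \cite{Gin12}. Sempliner and Yang \cite{SY26} proved that $\cc(\Gg)$ is normal and Cohen--Macaulay when the characteristic $p$ is zero or exceeds the Coxeter number (with $p\neq19$ for $E_7$ and $p\ne31$ for $E_8$). They conjectured the same for all pretty good primes. See also the preprints \cite{Cha20,SXY25}. At the other primes only a few cases have been studied. Roman found the irreducible components for $\pgl_n$ when $p\mid n$ \cite{Rom24} and for $\mathfrak{sp}_{2n}$ when $p=2$ \cite{Rom26}. Goyal \cite{Goy26} treated $\Gg_2$ at the small primes. Together with \cite{SY26}, his results show that $\cc(\Gg_2)$ is reduced in every characteristic, and Cohen--Macaulay except at $p=2$, although $3$ is also a bad prime.

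This example suggests that reducedness might need no hypothesis on $p$ at all. Our first result is that it does. From now on $p>0$, and a simple group means a semisimple group with irreducible root system, of any isogeny type.

\begin{theorem}\label{thm:nonred}
The scheme $\cc(\Gg)$ is not reduced in each of the following cases.
\begin{enumerate}
\item $p=2$, and $G$ is simple of type $E_7$ or $E_8$, adjoint of type $D_{2j}$ with $j\geq2$, half-spin of type $D_{2j}$ with $j\geq3$, or $\mathrm{Spin}_n$ with $n\in\{11,12,13,15,16,17\}$.
\item $p=3$, and $G$ is simple of type $E_8$ or adjoint of type $E_6$.
\item $p$ is arbitrary, and $G$ is the quotient of $\mathrm{SL}_p^3$ by the kernel of the product map $\mu_p^3\to\mu_p$.
\end{enumerate}
\end{theorem}

To our knowledge, these are the first reductive groups for which $\cc(\Gg)$ is shown to be non-reduced. The case of $E_8$ cannot be blamed on a poor choice of isogeny type: there is only one, and its Lie algebra is simple and self-dual. The primes in Theorem~\ref{thm:nonred} are not pretty good, so the conjecture of \cite{SY26} is not affected.

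Our second result answers the Cohen--Macaulay question. It explains the behavior of $\Gg_2$, since $2$ is the only torsion prime of $G_2$.

\begin{theorem}\label{thm:CM}
Let $G$ be a connected reductive group, assumed simple if $p=2$. Then $\cc(\Gg)$ is Cohen--Macaulay if and only if $p$ is not a torsion prime for $G$, or $(G,p)=(\mathrm{PGL}_2,2)$. In these cases it is also reduced. In all other cases it is not equidimensional.
\end{theorem}

Thus, for a simply connected simple group, the Cohen--Macaulay property fails exactly at $p=2$ outside types $A$ and $C$, at $p=3$ in types $F_4,E_6,E_7,E_8$, and at $p=5$ in type $E_8$.

The proofs have two ingredients.
\begin{enumerate}
\item Near a suitable semisimple element, $\cc(\Gg)$ is modeled on pairs of $p\times p$ matrices with $[X_i,Y_i]=\lambda_iI$, where $(\lambda_i)$ runs over a linear code. The code produces both nilpotents and components of the wrong dimension. Scalar commutators were used in this way for $\pgl_n$ in \cite{Rom24} and for $\mathfrak{psl}_4$ in \cite{Goy26}. The nilpotents come from the interaction of several factors.
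\item In very good characteristic we degenerate the scheme of commuting pairs in $G\times\Gg$ to a ring of sections on a component of the Steinberg variety. This step is needed because \cite{SY26} does not cover small primes. It rests on theorems of Bezrukavnikov--Riche \cite{BR12} and Mautner--Riche \cite{MR16}. A related degeneration for $\gl_n$ is due to Knutson \cite{Knu05}.
\end{enumerate}
For Theorem~\ref{thm:CM} we quote the case $(G_2,3)$ from \cite{Goy26}, where it is proved by computer, and the main theorem of \cite{Rom26}. Theorem~\ref{thm:nonred} uses only the first ingredient.

Theorem~\ref{thm:nonred} has a counterpart in topology. Kameko \cite{Kam19} found nilpotents in the mod $2$ cohomology of the classifying space of a central quotient of $\mathrm{SU}(2)^3$, and the examples known before were spin groups and $E_7$. We do not use these results.

\subsection{Future directions}
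We do not decide reducedness at the remaining torsion primes. The most interesting open cases are $E_8$ at $p=5$, $F_4$ at $p=2,3$, and the families $\mathrm{PGL}_n$ and $\mathrm{SO}_n$. One may ask whether Theorem~\ref{thm:nonred} lists all the simple groups with non-reduced commuting scheme. We also leave aside normality, which can fail at a non-torsion prime (Remark~\ref{rem:normal}).

\subsection{Structure of the paper}
Section~\ref{sec:back} fixes notation. Section~\ref{sec:code} introduces the code of a root subsystem, and Section~\ref{sec:nonred} proves Theorem~\ref{thm:nonred}. Section~\ref{sec:good} treats very good characteristic, and Section~\ref{sec:CM} proves Theorem~\ref{thm:CM}.

\section{Background and notation}\label{sec:back}

Fix a maximal torus of $G$, of dimension $r$, with character lattice $X^*$, cocharacter lattice $X_*$ and Lie algebra $\Hh=X_*\otimes K$. Let $\Phi$ be the root system and $W$ the Weyl group. The scheme $\cc(\Gg)$ is a cone. Hence it is reduced, or Cohen--Macaulay, as soon as it is so at the origin. If it is Cohen--Macaulay, it is equidimensional.

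A subset $\Psi\subseteq\Phi$ is \emph{closed} if $\Psi=\Phi\cap\ZZ\Psi$, and \emph{$p$-closed} if $\Psi=\Phi\cap(\ZZ\Psi+pX^*)$. For closed $\Psi$, the space $\Gg_\Psi:=\Hh\oplus\bigoplus_{\alpha\in\Psi}\Gg_\alpha$ is the Lie algebra of a reductive subgroup. The prime $p$ is a \emph{torsion prime} for $G$ if $X_*/\ZZ\Psi^\vee$ has $p$-torsion for some closed $\Psi$. By \cite{Ste75}, the torsion primes are the primes dividing the order of the fundamental group of $[G,G]$, together with the following primes for each simple factor:
\[
2\ \text{ for } B_n\,(n\geq3),\ D_n\,(n\geq4),\ G_2;\qquad 2,3\ \text{ for } F_4,E_6,E_7;\qquad 2,3,5\ \text{ for } E_8.
\]

\begin{lemma}\label{lem:slice}
Let $\Psi$ be $p$-closed. There is an open neighborhood $U$ of the origin in $\cc(\Gg_\Psi)$ and a smooth morphism $G\times U\to\cc(\Gg)$ of relative dimension $\dim\Gg_\Psi$. Consequently:
\begin{enumerate}
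\item If $\cc(\Gg)$ is reduced, or Cohen--Macaulay, then so is $\cc(\Gg_\Psi)$.
\item If $\cc(\Gg_\Psi)$ has an irreducible component of dimension $\dim\Gg_\Psi+d$, then $\cc(\Gg)$ has one of dimension $\dim\Gg+d$.
\item If $\cc(\Gg_\Psi)$ has a smooth point, then so does $\cc(\Gg)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $K$ is infinite, there is $s\in\Hh$ with $\Psi=\{\alpha:d\alpha(s)=0\}$. Put $\mathfrak m=\bigoplus_{\alpha\notin\Psi}\Gg_\alpha$. Let $\Omega\subseteq\Gg_\Psi$ be the open set where $\mathrm{ad}\,x$ is invertible on $\mathfrak m$. It contains $s$. The map
\[G\times\Omega\times\Gg\to\Gg\times\Gg,\qquad(g,x,y)\mapsto(\mathrm{Ad}_gx,\mathrm{Ad}_gy)\]
is smooth, because $[\Gg,x]+\Gg_\Psi=\Gg$. For $x\in\Omega$, the $\mathfrak m$-component of $[x,y]$ is an invertible matrix applied to the $\mathfrak m$-component of $y$. So the scheme-theoretic preimage of $\cc(\Gg)$ is $G\times\bigl(\cc(\Gg_\Psi)\cap(\Omega\times\Gg_\Psi)\bigr)$. As $s$ is central in $\Gg_\Psi$, we obtain $U$ by translating by $(-s,0)$. The consequences follow because the dilates of $U$ cover $\cc(\Gg_\Psi)$.
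\end{proof}

If no root lies in $pX^*$, we can take $\Psi=\emptyset$ and find that
\begin{equation}\label{eq:main}
\cc(\Gg)\text{ has an irreducible component of dimension }\dim\Gg+r.
\end{equation}
This applies for all odd $p$. For $p=2$ it applies to every simple group except $\mathrm{Sp}_{2n}$, $n\geq1$.

Let $\Gg_{\rm sc}\xrightarrow{\iota}\Gg\xrightarrow{\pi}\Gg_{\rm ad}$ be the maps coming from the simply connected cover of $[G,G]$ and from the adjoint group. Both are isomorphisms on root spaces. The kernel of $\iota$ is that of $\ZZ\Phi^\vee\otimes K\to X_*\otimes K$.

\begin{lemma}\label{lem:bracket}
There is a bilinear map $\{\cdot,\cdot\}:\Gg_{\rm ad}\times\Gg_{\rm ad}\to\Gg_{\rm sc}$, defined factor by factor, with $[x,y]=\iota\{\pi x,\pi y\}$. On a factor $\pgl_n$ it is the commutator of lifts to $\gl_n$. On a factor with $\Gg_{\rm sc}=\Gg_{\rm ad}$ it is the Lie bracket.
\end{lemma}

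\begin{proof}
For $h,h'$ in the Cartan subalgebra put $\{h,h'\}=0$ and $\{h,e_\alpha\}=-\{e_\alpha,h\}=d\alpha(h)e_\alpha$. Let $\{e_\alpha,e_\beta\}$ be the bracket in $\Gg_{\rm sc}$. All assertions hold on these spanning vectors.
\end{proof}

\section{The code of a root subsystem}\label{sec:code}

In this section $\Psi$ is a closed subsystem with $m$ irreducible components, all of type $A_{p-1}$. We apply Lemma~\ref{lem:bracket} to the maps $\sll_p^m\xrightarrow{\iota}\Gg_\Psi\xrightarrow{\pi}\pgl_p^m$.

\subsection{Equations}
Let $\alpha_{i,1},\dots,\alpha_{i,p-1}$ be the simple roots of the $i$-th component. The cocharacter $z_i:=\sum_jj\alpha_{i,j}^\vee=(1,\dots,1,1-p)$ reduces to the identity matrix in $\sll_p$. Define the \emph{code} of $\Psi$ by
\[\sC:=\Bigl\{c\in\FF_p^m:\ \sum_ic_iz_i\in pX_*\Bigr\},\qquad\sC_K:=\sC\otimes K.\]
We call the elements of $\sC$ words. The weight of a word is the size of its support. The kernel of $\iota$ consists of scalar matrices, so it equals $\{(\lambda_iI)_i:\lambda\in\sC_K\}$.

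For $x,y\in\Gg_\Psi$, let $X_i,Y_i\in\gl_p$ lift the components of $\pi x,\pi y$. By Lemma~\ref{lem:bracket}, the scheme $\cc(\Gg_\Psi)$ is defined by the conditions
\begin{equation}\label{eq:heis}
[X_i,Y_i]=\lambda_iI\quad(1\leq i\leq m),\qquad\lambda\in\sC_K.
\end{equation}
The trace is well defined on $\pgl_p$. Put
\[\sD:=\{(\Tr X_i)_i:\ x\in\Gg_\Psi\}\subseteq K^m.\]
The image of $\pi$ contains all traceless tuples, so it consists of all tuples whose vector of traces lies in $\sD$. When $p=2$, $\dim\sD$ is the rank of the image of $\Psi$ in $X^*/2X^*$.

\begin{lemma}\label{lem:CD}
We have $\sC_K\subseteq\sD$. If $\Psi$ has rank $r$, then $\sC_K=\sD$ and $\sC\simeq X_*/\ZZ\Psi^\vee$.
\end{lemma}

\begin{proof}
In the coweight lattice $\ZZ^p/\ZZ(1,\dots,1)$ we have $z_i/p=(0,\dots,0,-1)$. So for $c\in\sC$ the element $\sum c_iz_i/p\in X_*$ has vector of traces $-c$. If $\Psi$ has rank $r$, then $X_*$ lies in the coweight lattice $\ZZ\Psi^\vee+\sum\ZZ z_i/p$ of $\Psi$. Every element of $X_*$ then has this form modulo $\ZZ\Psi^\vee$.
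\end{proof}

\subsection{A subring of the coordinate ring}
Write $(\lambda,u,v)$ for a point of $\sC_K\times\sD\times\sD$ and define
\[\bb:=K[\sC_K\times\sD\times\sD]/(\lambda_iu_i,\ \lambda_iv_i:\ 1\leq i\leq m).\]
Similar ideals occur in the theory of hyperplane arrangements as ideals of pairs \cite{DS}.

\begin{proposition}\label{prop:sub}
The functions $\lambda_i$, $u_i=\Tr X_i$ and $v_i=\Tr Y_i$ define an injective homomorphism $\bb\to K[\cc(\Gg_\Psi)]$.
\end{proposition}

\begin{proof}
The homomorphism exists because $\lambda_i\Tr X_i=\Tr(X_i[X_i,Y_i])=0$, and likewise for $Y_i$.

Let $\bb'$ be the quotient of $K[a_1,b_1,\dots,a_m,b_m]\otimes K[\sD\times\sD]$ by the elements $a_iv_i$ and $b_iu_i$ and by the linear equations of $\sC_K$ evaluated at $(a_ib_i)_i$. The matrices $e=\sum_jE_{j,j+1}$ and $f=\sum_jjE_{j+1,j}$ satisfy $[e,f]=I$. Put
\[X_i=u_iE_{1,1}+a_ie,\qquad Y_i=v_iE_{1,1}+b_if.\]
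Their vectors of traces are $u$ and $v$, so a linear section of $\pi$ lifts them to $\Gg_\Psi\otimes\bb'$. Over $\bb'$ we have
\[[X_i,Y_i]=b_iu_i[E_{1,1},f]+a_iv_i[e,E_{1,1}]+a_ib_iI=a_ib_iI.\]
By \eqref{eq:heis} this is a $\bb'$-point of $\cc(\Gg_\Psi)$. The composite $\bb\to K[\cc(\Gg_\Psi)]\to\bb'$ sends $\lambda_i$ to $a_ib_i$ and fixes $u_i,v_i$.

Grade $\bb'$ by $\ZZ^m$, with $\deg a_i=-\deg b_i$ the $i$-th basis vector. In degree zero the polynomial ring is $K[a_1b_1,\dots,a_mb_m]\otimes K[\sD\times\sD]$. The degree zero part of the ideal is generated by $a_ib_iv_i$, $a_ib_iu_i$ and the equations of $\sC_K$. So the composite identifies $\bb$ with the degree zero part of $\bb'$.
\end{proof}

\subsection{An extra component}
We say that $\sC$ has \emph{full support} if no coordinate vanishes identically on it.

\begin{proposition}\label{prop:dim}
Suppose that $\Psi$ is $p$-closed and $\sC$ has full support. Then $\cc(\Gg)$ has an irreducible component of dimension $\dim\Gg+r+\varepsilon$, where
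\[\varepsilon:=\dim\sC-2\dim\sD-(p-3)m.\]
\end{proposition}

\begin{proof}
Fix a nonzero scalar $t$. A pair of $p\times p$ matrices with $[X,Y]=tI$ is a simple module over the Weyl algebra, and it is determined up to conjugacy by the scalars $X^p$ and $Y^p$ (see \cite[\S2]{Rom24}). There is exactly one way to add scalars to $X$ and $Y$ so that $X^p=Y^p=0$. Hence the images of these pairs in $\pgl_p^2$ form a single orbit, that of $(e,tf)$, of dimension $p^2-1$. They are traceless.

Put $z=\dim\ker\pi$. The open subset of $\cc(\Gg_\Psi)$ where all $\lambda_i\neq0$ is therefore non-empty, of dimension $2z+\dim\sC+m(p^2-1)$. The description of the image of $\pi$ gives
\[\dim\Gg_\Psi=z+m(p^2-2)+\dim\sD,\qquad r=z+m(p-2)+\dim\sD.\]
So this open subset has dimension $\dim\Gg_\Psi+r+\varepsilon$. Now apply Lemma~\ref{lem:slice}.
\end{proof}

For example, $2A_1\subset G_2$ at $p=2$ has $\sC=\{00,11\}$ and $\varepsilon=1$. This gives the dimension $17$ found in \cite{Goy26}.

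\subsection{$p$-closed subsystems}\label{sec:closed}

\begin{lemma}\label{lem:oddclosed}
If $p$ is odd, every closed subsystem $\Psi$ of type $mA_{p-1}$ is $p$-closed.
\end{lemma}

\begin{proof}
Suppose that a root $\beta\notin\Psi$ lies in $\ZZ\Psi+pX^*$. The root lattice of $A_{p-1}$ has index $p$ in the weight lattice. So the orthogonal projection $\bar\beta$ of $\beta$ to the span of $\Psi$ lies in $\ZZ\Psi$, and $\delta:=\beta-\bar\beta\neq0$. If $\bar\beta=0$, then $\beta^\vee$ kills $\ZZ\Psi$, so $p$ divides $\langle\beta,\beta^\vee\rangle=2$. Hence $\bar\beta\neq0$.

Normalize the invariant form on the irreducible component of $\Phi$ containing $\beta$ so that short roots have squared length $2$. Its root lattice is even and contains $\delta$. The functional $(\delta,\cdot)$ lies in the coroot lattice and kills $\ZZ\Psi$. Thus $(\delta,\delta)=(\delta,\beta)$ is divisible by $2p$. This contradicts $0<(\delta,\delta)<(\beta,\beta)\leq6$.
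\end{proof}

Now let $p=2$ and let $\Psi=\{\pm\alpha_1,\dots,\pm\alpha_m\}$, with the $\alpha_i$ orthogonal. Every element of $\ZZ\Psi+2X^*$ pairs evenly with every $\alpha_i^\vee$. So $\Psi$ is $2$-closed if each root outside $\Psi$ pairs oddly with some $\alpha_i^\vee$. For a long root $\alpha$ and a root $\beta\neq\pm\alpha$ we have $|\langle\beta,\alpha^\vee\rangle|\leq1$. It follows that the following subsystems, which we call \emph{standard}, are $2$-closed:
\begin{itemize}
\item in types $B_n$ and $D_n$, the roots $\pm e_{2i-1}\pm e_{2i}$ for $2i\leq n$, together with $\pm e_n$ in type $B_n$ with $n$ odd;
\item in types $A$ and $E$, a maximal orthogonal set of roots and their negatives;
\item in type $C_n$, the long roots, and in type $F_4$, four orthogonal long roots and their negatives;
\item in type $G_2$, two orthogonal roots and their negatives.
\end{itemize}

\section{Proof of Theorem~\ref{thm:nonred}}\label{sec:nonred}

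By Lemma~\ref{lem:slice} and Proposition~\ref{prop:sub}, it suffices to find a $p$-closed subsystem of type $mA_{p-1}$ for which $\bb$ is not reduced. All our subsystems have rank $r$. So $\sD=\sC_K$, and $\bb$ depends only on the code. It is graded by the degrees in $\lambda$, $u$ and $v$.

\subsection{Two sources of nilpotents}
A code is \emph{intersecting} if the supports of any two nonzero words meet.

\begin{lemma}\label{lem:inter}
If $\sC$ is intersecting and $\dim\sC\geq2$, then $\bb$ is not reduced.
\end{lemma}

\begin{proof}
The vectors of $\sC_K$ supported in a given set form a subspace defined over $\FF_p$. Hence the support of a nonzero vector of $\sC_K$ contains the support of a nonzero word. So $\lambda=0$ or $u=0$ at every $K$-point of $\Spec\bb$, and every bilinear form in $(\lambda,u)$ is nilpotent in $\bb$. The forms that are zero in $\bb$ are spanned by the $\lambda_iu_i$, so they are symmetric. Since $\dim\sC\geq2$, there is a form that is not symmetric.
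\end{proof}

For the second source take $p=2$. Index the coordinates of $\FF_2^{2j}$ by $i+$ and $i-$ for $1\leq i\leq j$. Let $P_i$ be the word with support $\{i+,i-\}$, and let $\tau$ be the word with support $\{1+,\dots,j+\}$. Define
\[\mathsf A_j:=\mathrm{span}(\tau,P_1,\dots,P_j),\qquad\mathsf S_j:=\mathrm{span}(\tau,P_1+P_2,\dots,P_1+P_j).\]

\begin{lemma}\label{lem:cubic}
If $\sC=\mathsf A_j$ with $j\geq2$, or $\sC=\mathsf S_j$ with $j\geq4$, then
\[F:=(\lambda_{1+}+\lambda_{1-})(u_{1-}v_{2-}+u_{2-}v_{1-})\]
is a nonzero nilpotent element of $\bb$.
\end{lemma}

\begin{proof}
For $c\in\sC_K$, the sum $\delta(c)=c_{i+}+c_{i-}$ does not depend on $i$. Consider a $K$-point of $\Spec\bb$ with $\delta(\lambda)\neq0$. For each $i$, one of $\lambda_{i+},\lambda_{i-}$ is nonzero, and $u$ and $v$ both vanish at that coordinate. So $(u_{i-},v_{i-})$ is either $(0,0)$ or $(\delta(u),\delta(v))$, and the second factor of $F$ vanishes. Thus $F$ vanishes at every $K$-point and is nilpotent.

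Put $(a,b)=(P_1,P_2)$ for $\mathsf A_j$, and $(a,b)=(P_1+P_3,P_2+P_4)$ for $\mathsf S_j$. These are words with disjoint supports. On trilinear forms $Q(\lambda,u,v)$ define
\[\Lambda(Q):=Q(\tau,a,b)+Q(a,\tau,b)+Q(b,a,\tau).\]
For a coordinate $x$ and a linear form $\ell$ we find
\begin{align*}
\Lambda(\lambda_xu_x\ell(v))&=2\tau_xa_x\ell(b)+a_xb_x\ell(\tau)=0,\\
\Lambda(\lambda_xv_x\ell(u))&=2\tau_xb_x\ell(a)+a_xb_x\ell(\tau)=0.
\end{align*}
So $\Lambda$ kills the trilinear part of the ideal defining $\bb$. But $\Lambda(F)=F(\tau,a,b)=1$.
\end{proof}

\subsection{Odd characteristic and the group in (3)}
For the group in (3), take $\Psi=\Phi$. Then $\sC=\{c\in\FF_p^3:c_1+c_2+c_3=0\}$. Its nonzero words have weight at least $2$, so Lemma~\ref{lem:inter} applies, for every $p$. Explicitly, the relations give $\lambda_1u_2=-\lambda_2u_1$, so the nonzero element $\lambda_1u_2$ has square zero.

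For $p=3$, take $4A_2\subset E_8$ and $3A_2\subset E_6$. These are $3$-closed by Lemma~\ref{lem:oddclosed}. Comparing discriminants shows that $\ZZ\Psi^\vee$ has index $9$ in the lattice $X_*=E_8$, respectively $X_*=E_6^*$. So $\dim\sC=2$. A word of weight $w$, lifted to entries $0,\pm1$, gives a vector of $X_*$ of squared length $2w/3$. In the even lattice $E_8$ this forces $w=3$ for nonzero words. In $E_6^*$, whose minimum is $4/3$, it forces $w\geq2$. Both codes are intersecting.

\subsection{Characteristic $p=2$}
We use the standard subsystems. In types $B$ and $D$, attach the coordinate $i\pm$ to the coroot $e_{2i-1}\pm e_{2i}$. A vector of $\FF_2^m$ lies in $\sC$ when the corresponding half-sum of coroots lies in $X_*$. The half-sum for $P_i$ is $e_{2i-1}$, and the half-sum for $\tau$ is $(\frac12,\dots,\frac12)$.

The adjoint group of type $D_{2j}$ therefore has code $\mathsf A_j$, and the half-spin group has code $\mathsf S_j$. Lemma~\ref{lem:cubic} covers all the stated cases except $\mathsf S_3$. This code has length $6$. Its nonzero words have weight $3$ or $4$, and it does not contain the all-ones word. So it is intersecting, and Lemma~\ref{lem:inter} applies.

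For a spin group, $X_*$ consists of the integer vectors with even sum. Divide the coordinates into blocks: the pairs $\{i+,i-\}$, and the coordinate of the short root if there is one. The words are the unions of an even number of blocks. Repeating a coordinate does not change $\bb$, so we may replace $\sC$ by the even weight code on the set of blocks. For $\mathrm{Spin}_{11},\mathrm{Spin}_{12},\mathrm{Spin}_{13}$ there are three blocks, and this code is intersecting. For $\mathrm{Spin}_{15},\mathrm{Spin}_{16},\mathrm{Spin}_{17}$ there are four blocks, and it is $\mathsf A_2$.

The $E_8$ lattice is the half-spin lattice of $D_8$. So the code of $E_8$ is $\mathsf S_4$, and Lemma~\ref{lem:cubic} applies. This is the extended Hamming code. It is self-orthogonal, with weights $0,4,8$.

Finally, realize $E_7$ as the roots of $E_8$ orthogonal to one root of $\Psi$. Its coroot lattice is the orthogonal complement of that root, and its coweight lattice is the orthogonal projection of the $E_8$ lattice. So the code of the simply connected group consists of the words of $\mathsf S_4$ vanishing at one coordinate. It has length $7$, dimension $3$ and nonzero weight $4$, so it is intersecting. The code of the adjoint group is $\mathsf S_4$ with one coordinate deleted. It still has dimension $4$. The deleted equations follow from the others, because $\sum_x\lambda_xu_x=\sum_x\lambda_xv_x=0$ identically on $\mathsf S_4$. So $\bb$ is the same ring as for $E_8$. This proves Theorem~\ref{thm:nonred}.\qed

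\section{Very good characteristic}\label{sec:good}

In this section $G$ is simple and simply connected, and $p$ is very good: it is good for $G$, and it does not divide $n$ in type $A_{n-1}$.

\begin{theorem}\label{thm:good}
Under these hypotheses, $\cc(\Gg)$ is Cohen--Macaulay and reduced.
\end{theorem}

We will work with $\mathcal I:=\{(g,x)\in G\times\Gg:\mathrm{Ad}_gx=x\}$. There is a $G$-equivariant morphism $\log:G\to\Gg$ that sends $1$ to $0$ and is \'etale at $1$ \cite[\S9.3]{BaR85}. Its differential at $g$ sends the value of the conjugation vector field of $x$ to $[x,\log g]$. So near $(1,0)$, the scheme $\mathcal I$ is the preimage of $\cc(\Gg)$ under the \'etale map $\log\times\mathrm{id}$. It is therefore enough to show that $S:=K[\mathcal I]$ is Cohen--Macaulay and reduced.

From now on $\lambda,\mu,\nu$ denote dominant weights, $\lambda^*=-w_0\lambda$, and $W_\lambda$ is the stabilizer of $\lambda$. Let $B$ be the Borel subgroup of the negative roots. Let $\nabla(\lambda)=H^0(G/B,\oo(\lambda))$, and let $V_\lambda\twoheadrightarrow\nabla(\lambda)$ be the indecomposable tilting module, so that $V_\lambda^*\simeq V_{\lambda^*}$. Put
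\[A=K[\Gg],\quad R=K[\Hh],\quad R_\lambda=R^{W_\lambda},\quad A_\lambda=A\otimes_{R^W}R_\lambda,\quad\widetilde A=A\otimes_{R^W}R.\]
Let $\tg=G\times_B\mathfrak b$, and let $\tN$ be the zero fiber of $\tg\to\Hh$. If $P\supseteq B$ is the parabolic subgroup with Weyl group $W_\lambda$, put
\[\widetilde M_\lambda=H^0(\tg,\oo(\lambda)),\qquad M_\lambda=H^0(G\times_P\mathfrak p,\oo(\lambda)).\]

We use the following standard facts. The ring $R$ is free over each $R_\lambda$ \cite{Dem73}. The module $A$ has a good filtration, and tensor products preserve good filtrations \cite[II.4]{Jan03}. We have $H^{>0}(\tg,\oo(\lambda))=0$, by the same statement for $\tN$ \cite{KLT99}. Finally $\widetilde M_0=\widetilde A$ \cite[\S3.4]{BMR08}, and the same statement for Levi subalgebras gives
\begin{equation}\label{eq:levi}
\widetilde M_\lambda=M_\lambda\otimes_{R_\lambda}R.
\end{equation}

\subsection{A component of the Steinberg variety}
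Let $Z\subseteq\tg\times_\Gg\tg$ be the closure of the set of triples $(x,B',B'')$ with $x$ regular semisimple and $B',B''$ opposite. The braid group of $W\ltimes X^*$ is generated by elements $T_y$, $y\in W\ltimes X^*$, with $T_yT_{y'}=T_{yy'}$ when lengths add. Write $t_\lambda$ for the translation by $\lambda$ and $\theta_\lambda=T_{t_\lambda}$. We need three known results.

\begin{enumerate}
\item[(a)] This group acts weakly on the right on $D^b\mathrm{Coh}(\tg)$ and $D^b\mathrm{Coh}(\tN)$, compatibly with derived restriction. The element $\theta_\lambda$ acts by tensoring with $\oo(\lambda)$. On $\tg$, the element $T_{w_0}$ acts by the integral transform with kernel $\oo_Z$. The variety $Z$ is Cohen--Macaulay of dimension $\dim\Gg$ \cite[\S\S1--2]{BR12}.
\item[(b)] For a simple reflection $s\in W$ and $F\in D^b\mathrm{Coh}(\tg)$, we have $\oo\cdot T_s\simeq\oo$ and $R\Gamma(F\cdot T_s)\simeq R\Gamma(F)$. There are distinguished triangles $F\cdot T_s^{-1}\to\Theta_sF\to F$ and $F\to\Theta_sF\to F\cdot T_s$, where $\Theta_s$ is the reflection functor \cite{Ri08,BR12}. For the affine simple reflection $s_0$, the element $T_{s_0}$ is conjugate to some $T_s$ \cite[\S2.1]{BM13}.
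\item[(c)] On $\tN$ there is a distinguished triangle $\mathcal K_\mu\to V_\mu\otimes\oo\to\oo(\mu)$ in which $\mathcal K_\mu$ is an iterated extension of objects $\oo(\nu)\cdot T_v^{-1}$ with $v\in W$. Indeed, by \cite[\S\S3--4]{MR16}, the costandard exotic sheaves have this form, $\oo(\mu)$ is one of them, and $V_\mu\otimes\oo$ is the corresponding indecomposable tilting object.
\end{enumerate}

The next argument is a form of the braid positivity used in \cite{BM13,MR16}.

\begin{lemma}\label{lem:van}
For $v,w\in W$, the object $\oo(\mu)\cdot T_v^{-1}T_w\theta_\lambda$ has no hypercohomology in positive degrees, on $\tg$ or on $\tN$. In particular,
\[H^{>0}(Z,\oo(\mu,\lambda))=H^{>0}(Z,\omega_Z(\mu,\lambda))=0.\]
\end{lemma}

\begin{proof}
The statement for $\tN$ follows from that for $\tg$ by applying $-\otimes^L_RK$. Let $\mathcal P$ be the smallest class of objects on $\tg$ that contains all $\oo\cdot T_y$ and is closed under extensions and the shift $[1]$. If $y\in Wt_\nu W$, then $T_y=b\theta_\nu b'$ with $b,b'$ in the braid group of $W$. So $R\Gamma(\oo\cdot T_y)\simeq R\Gamma(\oo(\nu))$ by (b). Hence objects of $\mathcal P$ have no hypercohomology in positive degrees.

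Let $s$ be a finite or affine simple reflection. By (b), $F\cdot T_s$ is an iterated extension of $F\cdot T_s^{-1}$, $F$ and $F[1]$. Take $F=\oo\cdot T_y$. One of $F\cdot T_s$ and $F\cdot T_s^{-1}$ is $\oo\cdot T_{ys}$, so in either case $F\cdot T_s\in\mathcal P$. Elements of length zero permute the generators of $\mathcal P$. Thus $\mathcal P$ is stable under every $T_y$.

Write $v=v'v''$ with $v''\in W_\mu$ and $v'$ shortest in $vW_\mu$. The element $T_{v''}$ commutes with $\theta_\mu$ and fixes $\oo$, and $\ell(t_\mu v'^{-1})=\ell(t_\mu)-\ell(v')$. Therefore $\oo(\mu)\cdot T_v^{-1}\simeq\oo\cdot T_{t_\mu v'^{-1}}$ lies in $\mathcal P$. This proves the first assertion.

For the second, take $(v,w)=(1,w_0)$ and $(w_0,1)$. The inverse of $T_{w_0}$ is its right adjoint. This has kernel $\omega_Z$, because $Z$ is Cohen--Macaulay and the canonical bundle of $\tg$ is trivial.
\end{proof}

Both projections $Z\to\tg$ are proper and birational. They give two identifications of $H^0(Z,\oo)$ with $\widetilde A$, which differ by $w_0$. Tensor products over $\widetilde A$ or $A_\lambda$ below use these identifications.

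\begin{lemma}\label{lem:mult}
Multiplication $\widetilde M_\mu\otimes_{\widetilde A}\widetilde M_\lambda\to H^0(Z,\oo(\mu,\lambda))$ is an isomorphism.
\end{lemma}

\begin{proof}
We first work on $\tN$. Call $F$ \emph{generated} if, for all $\lambda$, we have $H^{>0}(F(\lambda))=0$ and the map
\[\psi_F:H^0(F)\otimes_{H^0(\oo)}H^0(\oo(\lambda))\to H^0(F(\lambda))\]
is onto. Extensions of generated objects are generated.

Apply $T_w$ to the triangle in (c). The middle term remains a trivial bundle, and $H^1((\mathcal K_\mu\cdot T_w)(\lambda))=0$ by Lemma~\ref{lem:van}. Hence $\oo(\mu)\cdot T_w$ is generated, for all $\mu$ and all $w\in W$. Since $T_v^{-1}T_{w_0}=T_{v^{-1}w_0}$, the object $\mathcal K_\mu\cdot T_{w_0}$ is generated too. Now compare the maps $\psi$ for the three terms of
\[\mathcal K_\mu\cdot T_{w_0}\to V_\mu\otimes\oo\to\oo(\mu)\cdot T_{w_0}.\]
Their sources and their targets form right exact sequences. The first map is onto and the second is bijective. So the third is bijective.

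By the vanishing of higher cohomology, this third map is obtained from the map of the lemma by applying $-\otimes_RK$. The zero fiber of $Z\to\Hh$ lies in $\tN\times_\Gg\tN$, which has dimension $\dim Z-r$. So coordinates on $\Hh$ form a regular sequence on $Z$. Together with Lemma~\ref{lem:van}, this gives $\mathrm{Tor}_1^R(H^0(Z,\oo(\mu,\lambda)),K)=0$. The graded Nakayama lemma now shows that the cokernel, and then the kernel, of our map vanish.
\end{proof}

\subsection{A presentation of $M_\lambda$}
Restriction of sections gives a map $V_\lambda\otimes A\to\nabla(\lambda)\otimes A\to M_\lambda$. In the next lemma, all maps are $A$-linear and $G$-equivariant.

\begin{lemma}\label{lem:pres}
The map $V_\lambda\otimes A\to M_\lambda$ is onto. Its kernel is a sum of images of maps $V_\mu\otimes A\to V_\lambda\otimes A$ with $\mu<\lambda$. Every map $V_\lambda\otimes A\to M_\lambda$ lifts to an endomorphism of $V_\lambda\otimes A$.
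\end{lemma}

\begin{proof}
Work in the derived category of $G$-equivariant $A$-modules. There are no higher Ext groups between the modules $V_\mu\otimes A$, because $V_\mu^*\otimes V_\nu\otimes A$ has a good filtration. Let $\mathcal T$ consist of the summands of finite sums of the $V_\mu\otimes A$ with $\mu<\lambda$. Put $M^\bullet=R\Gamma(G\times_P\mathfrak p,\oo(\lambda))$, and let $Q$ be the cone of $V_\lambda\otimes A\to M^\bullet$.

The Koszul resolution on $G/P\times\Gg$ builds $M^\bullet$ from the complexes $R\Gamma(G/P,\Omega^j(\lambda))\otimes A[j]$. The term with $j=0$ is $\nabla(\lambda)\otimes A$. For $j>0$, the weights of the fiber of $\Omega^j(\lambda)$ are $\lambda-\sigma$, where $\sigma$ is a sum of $j$ distinct positive roots outside the Levi subgroup. For $w\in W$ we have $w\lambda+w(\rho-\sigma)\leq\lambda+\rho$. Equality would force $w\in W_\lambda$ and $\sigma=\rho-w^{-1}\rho$, which is impossible. By strong linkage \cite[II.6.13]{Jan03}, the cohomology for $j>0$ has only composition factors of highest weight less than $\lambda$. So does the kernel of $V_\lambda\to\nabla(\lambda)$. Hence $Q$ is represented by a bounded complex with terms in $\mathcal T$.

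Next we claim that $R\Hom(V_\mu\otimes A,M^\bullet)=R\Gamma(P,V_\mu^*\otimes K[\mathfrak p]\otimes K_\lambda)$ vanishes for $\mu<\lambda$. Take a central cocharacter $\zeta$ of the Levi subgroup that is positive on the other simple roots. Since $\mu$ is dominant, $\lambda-\mu$ is not a sum of roots of the Levi subgroup. So all $\zeta$-weights of the coefficient module are positive. The $\zeta$-weights of functions on the unipotent radical of $P$ are non-negative. Thus the cohomology of the unipotent radical has no $\zeta$-invariants, and the claim follows.

Consequently $\Hom(F,Q[n])=0$ for $F\in\mathcal T$ and $n\geq0$. If the last term of our complex is in a degree $n\geq0$, its inclusion is therefore null-homotopic, and the last differential is a split surjection. So we may assume that the complex lies in negative degrees. Then $H^0(Q)=0$, the module $H^{-1}(Q)$ is a quotient of an object of $\mathcal T$, and $\Hom(V_\lambda\otimes A,Q)=0$. These give the three assertions.
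\end{proof}

\subsection{Proof of Theorem~\ref{thm:good}}
Put $L_\lambda=\oo_Z(\lambda^*,\lambda)$ and $E_\lambda=H^0(Z,L_\lambda)$. The ring $E=\bigoplus_\lambda E_\lambda$ is a domain. By \eqref{eq:levi} and Lemma~\ref{lem:mult},
\begin{equation}\label{eq:EN}
E_\lambda=N_\lambda\otimes_{R_\lambda}R,\qquad\text{where}\quad N_\lambda:=M_{\lambda^*}\otimes_{A_\lambda}M_\lambda.
\end{equation}
So $N_\lambda\subseteq E_\lambda$ is a torsion-free $A$-module of rank $|W\lambda|$. By Lemma~\ref{lem:pres}, the sum $N=\bigoplus_\lambda N_\lambda$ is the image in $E$ of the ring $\bigoplus_\lambda\nabla(\lambda^*)\otimes\nabla(\lambda)\otimes A$.

Filter $K[G]$ by letting the $n$-th term be spanned by the matrix coefficients of the $V_\lambda$ with $\langle\lambda,2\rho^\vee\rangle\leq n$. The associated graded ring is $\bigoplus_\lambda\nabla(\lambda^*)\otimes\nabla(\lambda)$; see \cite[II.4.20]{Jan03} and \cite[\S15]{Gro97}. Give $S$ the filtration induced from $K[G]\otimes A$. Then $\mathrm{gr}\,S$ and $N$ are quotients of the same ring.

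\begin{proposition}
We have $\mathrm{gr}\,S\simeq N$.
\end{proposition}

\begin{proof}
For a finite-dimensional $G$-module $V$ and $\xi\in V^*\otimes A$, $\eta\in V\otimes A$, let $c(\xi,\eta)\in S$ be the function $\langle\xi(x),g\eta(x)\rangle$. An equivariant map $\phi:V\otimes A\to V'\otimes A$ satisfies $g\phi(x)=\phi(x)g$ on $\mathcal I$. Therefore
\begin{equation}\label{eq:dinat}
c(\xi,\phi\eta)=c(\phi^*\xi,\eta).
\end{equation}
Take $V=V_\lambda$. By \eqref{eq:dinat} and Lemma~\ref{lem:pres}, the class of $c(\xi,\eta)$ in $\mathrm{gr}\,S$ depends only on the images of $\xi$ in $M_{\lambda^*}$ and of $\eta$ in $M_\lambda$.

Let $a\in R_\lambda$, and lift multiplication by $a$ on $M_\lambda$ to an endomorphism $\phi$ of $V_\lambda\otimes A$. For regular $h\in\Hh$, the operator $\phi(h)$ acts on the weight line $w\lambda$ by $a(w^{-1}h)$. Its transpose acts by the same scalar on the dual line, which is the fiber of $\oo(\lambda^*)$ at the opposite Borel subgroup. By equivariance and density, $\phi^*$ lifts multiplication by $w_0(a)$ on $M_{\lambda^*}$. So \eqref{eq:dinat} shows that our pairing is balanced over $A_\lambda$. We obtain a surjection of rings $N\to\mathrm{gr}\,S$.

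The geometric generic fiber of $\mathcal I\to\Gg$ is a maximal torus. There the $n$-th term of the filtration is spanned by the characters in the orbits $W\lambda$ with $\langle\lambda,2\rho^\vee\rangle\leq n$. So the two rings have the same rank over $A$ in each degree. Since $N$ is torsion-free, the surjection is an isomorphism.
\end{proof}

\begin{proposition}
The ring $N$ is Cohen--Macaulay.
\end{proposition}

\begin{proof}
For a set $J$ of simple roots, let $\varpi_J$ be the sum of the corresponding fundamental weights, and put $E^J=\bigoplus_\lambda E_{\lambda+\varpi_J}$. Let $Y=\Spec_Z\bigoplus_\lambda L_\lambda$. This is a vector bundle of rank $r$ over $Z$. It is Cohen--Macaulay and proper over $\Spec E$, and its dualizing sheaf is the pullback of $\omega_Z\otimes L_\rho$. By Lemma~\ref{lem:van} we have $E^J=R\Gamma(Y,L_{\varpi_J})$. Its Grothendieck dual is
\[\bigoplus_\lambda R\Gamma(Z,\omega_Z\otimes L_{\lambda+\rho-\varpi_J})[\dim Y],\]
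which lies in a single degree by the same lemma. So $E^J$ is a Cohen--Macaulay module of pure dimension $\dim Y$.

We now filter $N\otimes_{R^W}R$ by such modules. List $W=\{w_1,w_2,\dots\}$ by non-decreasing length. Define ring homomorphisms
\[q_i:N\otimes_{R^W}R\to E,\qquad q_i(n\otimes a)=n\,w_i(a).\]
They are onto by \eqref{eq:EN}. Let $I_i$ be the intersection of the kernels of $q_1,\dots,q_{i-1}$.

In degree $\lambda$, the map $q_i$ is obtained by applying $N_\lambda\otimes_{R_\lambda}-$ to the map $R_\lambda\otimes_{R^W}R\to R$ given by the same formula. The source of this last map is the equivariant cohomology ring of a partial flag variety. Up to a twist by $w_i$, the map is restriction to the fixed point $w_i^{-1}$. The Schubert basis is triangular for these restrictions \cite{Dem73,KK86}. Thus they have no common kernel, and the $i$-th one sends the common kernel of the earlier ones onto $d_iR$ if $w_i$ is shortest in $W_\lambda w_i$, and to zero otherwise. Here $d_i\neq0$ is a product of roots that does not depend on $\lambda$.

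These subquotients are free over $R_\lambda$, and $d_i$ is a non-zero divisor on $E$. So the description remains valid after tensoring with $N_\lambda$. Finally, $w_i$ is shortest in $W_\lambda w_i$ exactly when $\lambda-\varpi_{J_i}$ is dominant, where $J_i=\{\alpha:s_\alpha w_i<w_i\}$. We conclude that the ideals $I_i$ filter $N\otimes_{R^W}R$ with quotients
\[I_i/I_{i+1}\simeq d_iE^{J_i}\simeq E^{J_i}.\]
Hence $N\otimes_{R^W}R$ is Cohen--Macaulay. By faithful flatness, so is $N$.
\end{proof}

Thus $\mathrm{gr}\,S$ is Cohen--Macaulay and reduced, so $S$ is reduced. The Rees algebra of $S$ is positively graded by the sum of the filtration degree and the degree in $x$. Its quotient by the Rees parameter is $\mathrm{gr}\,S$, so it is Cohen--Macaulay. Inverting the parameter shows that $S$ is Cohen--Macaulay. This proves Theorem~\ref{thm:good}.\qed

\section{Proof of Theorem~\ref{thm:CM}}\label{sec:CM}

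We first treat the primes that are not very good in type $A$.

\begin{proposition}\label{prop:sl}
Suppose that $p\mid n$ and $n>2$. Then $\Tr X,\Tr Y$ is a regular sequence on $K[\cc(\gl_n)]$, and $\cc(\sll_n)$ is Cohen--Macaulay and reduced.
\end{proposition}

\begin{proof}
The prime $p$ is very good for $\mathrm{SL}_{n+1}$, and $\gl_n$ is the centralizer of $\mathrm{diag}(1,\dots,1,0)\in\sll_{n+1}$. By Theorem~\ref{thm:good} and Lemma~\ref{lem:slice}, $\cc(\gl_n)$ is Cohen--Macaulay. Its dimension is $n^2+n$.

Fix a Jordan type with $s$ distinct eigenvalues. The commuting pairs $(X,Y)$ with $X$ of this type form a set of dimension $n^2+s$. If some eigenvalue has multiplicity prime to $p$, then $\Tr X$ is a nonzero linear form in the eigenvalues, and $\Tr Y$ is a nonzero linear form on the centralizer of $X$. So the traceless pairs form a set of dimension at most $n^2+s-2$. Otherwise $s\leq n/p\leq n-2$. Hence $\dim\cc(\sll_n)\leq n^2+n-2$. So the traces form a regular sequence, and $\cc(\sll_n)$ is Cohen--Macaulay.

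It remains to prove generic reducedness. By the same count, there are two possibilities at the generic point of a component. Either $s=n$, or $(n,p)\in\{(3,3),(4,2)\}$, all multiplicities equal $p$, and the trace vanishes on the centralizer of $X$. In the second case all Jordan blocks have size $p$. So $X$ is regular in both cases. Over the regular locus we can write $Y=\sum_{j<n}r_jX^j$, and $\cc(\sll_n)$ is the hypersurface $\sum_jr_j\Tr(X^j)=0$ in $\sll_n^{\rm reg}\times\mathbb A^n$. It is smooth where $X$ has distinct eigenvalues. In the two special cases its equation is $r_{n-1}e_{n-1}(X)=0$, where the $e_j$ are the coefficients of the characteristic polynomial. This is reduced, because $(e_1,\dots,e_n)$ is a smooth map on regular matrices.
\end{proof}

\subsection{Odd characteristic}
Suppose first that $p$ is not a torsion prime. Then $\iota$ is injective. Each simple factor of $G$ is of one of three kinds: $p$ is very good for it; it has type $G_2$ and $p=3$; or it has type $A_{n-1}$ with $p\mid n$. For the first two kinds, $\Gg_{\rm sc}=\Gg_{\rm ad}$, and the commuting scheme is Cohen--Macaulay and reduced by Theorem~\ref{thm:good} and \cite[Theorem 1.3]{Goy26}.

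Let $\pgl_{n_1},\dots,\pgl_{n_m}$ be the factors of $\Gg_{\rm ad}$ of the third kind. The image of $\pi$ contains the image of $\Gg_{\rm sc}$. So it is defined by requiring the vector of traces in these factors to lie in a subspace $\sD\subseteq K^m$. By Lemma~\ref{lem:bracket}, up to affine space factors, $\cc(\Gg)$ is the product of the commuting schemes of the first two kinds and of
\[\mathcal F=\Bigl\{(X_i,Y_i)_i\in\prod_i\cc(\gl_{n_i}):\ (\Tr X_i)_i,\ (\Tr Y_i)_i\in\sD\Bigr\}.\]
By Proposition~\ref{prop:sl}, linear coordinates on $\sD\times\sD$ form a regular sequence on $K[\mathcal F]$, with quotient the coordinate ring of $\prod_i\cc(\sll_{n_i})$. Both the Cohen--Macaulay property and reducedness lift along a homogeneous regular sequence in a positively graded ring. So $\cc(\Gg)$ is Cohen--Macaulay and reduced.

Now suppose that $p$ is a torsion prime. Choose a minimal closed $\Psi$ such that $X_*/\ZZ\Psi^\vee$ has an element $y$ of order $p$. (Compare the reduction to type $A$ in \cite{BFM02}.) Expand a representative of $y$ in the simple coroots of $\Psi$. No coefficient is an integer, since otherwise we could delete that simple root. So the projection of $y$ to each component is a coweight of order $p$ modulo the coroot lattice. As $p$ is odd, the component has type $A_{n-1}$ with $p\mid n$, or type $E_6$. In type $E_6$, the coefficient of any coweight at the branch node is an integer. In type $A_{n-1}$, the $j$-th coefficient is congruent to $ja/p$ modulo $\ZZ$ for some integer $a$, which forces $n=p$.

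Thus $\Psi$ has type $mA_{p-1}$, and $y$ gives a word with no zero coordinate. By Lemma~\ref{lem:oddclosed}, $\Psi$ is $p$-closed. By Lemma~\ref{lem:CD},
\[\varepsilon=\dim\sC-2\dim\sD-(p-3)m\leq-\dim\sC<0.\]
Proposition~\ref{prop:dim} and \eqref{eq:main} show that $\cc(\Gg)$ is not equidimensional.

\begin{remark}\label{rem:normal}
For $p=3$, the equation $r_2e_2=0$ shows that $\cc(\sll_3)$ is not normal. The long roots of $G_2$ form a $3$-closed subsystem with $\Gg_\Psi=\sll_3$. So the smooth morphism of Lemma~\ref{lem:slice} shows that $\cc(\Gg_2)$ is not normal in characteristic $3$.
\end{remark}

\subsection{Characteristic $p=2$}
Let $G$ be simple. If $2$ is not a torsion prime, then $\Gg=\sll_n$ with $n\geq3$, or $G=\mathrm{Sp}_{2n}$ with $n\geq1$. Theorem~\ref{thm:good} and Proposition~\ref{prop:sl} cover the first case.

In the second case, $\cc(\Gg)$ is irreducible of dimension $\dim\Gg+2n$ by \cite[Theorem A]{Rom26}. As observed there, the bracket takes values in the subspace $\mathfrak{so}_{2n}$, which has codimension $2n$. So $\cc(\Gg)$ is a complete intersection. The standard subsystem has $\Gg_\Psi=\sll_2^n$, and $\cc(\sll_2)$ is a reduced quadric hypersurface. By Lemma~\ref{lem:slice}, $\cc(\Gg)$ has a smooth point. Hence it is reduced.

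For $\mathrm{PGL}_2$ the equations are $x_0y_1-x_1y_0=x_0y_2-x_2y_0=0$ in six variables. There are two components of dimension $4$: the locus $x_0=y_0=0$, and the locus where $x$ and $y$ are linearly dependent. The two differentials are generically independent on both. So this is a reduced complete intersection.

In all remaining cases, no root lies in $2X^*$, so \eqref{eq:main} holds. By Proposition~\ref{prop:dim}, it suffices to find a $2$-closed subsystem of type $mA_1$ whose code has full support and for which
\[\varepsilon=m+\dim\sC-2\dim\sD\neq0.\]

\emph{Types $B$, $C$, $D_{2j}$, $E_7$, $E_8$, $F_4$, $G_2$, of rank at least $2$.} The standard subsystem has rank $r$, so $\sC_K=\sD$. The code has full support because no root lies in $2X^*$. The coroot of a long root pairs oddly with some root, so it does not lie in $2X_*$. Hence $\sC\neq\FF_2^m$, and $\varepsilon=m-\dim\sC>0$.

\emph{Type $A$.} Here $G=\mathrm{SL}_{2m}/\mu_d$ with $d$ even and $m\geq2$. Take every second simple root, starting with the first. A half-sum of some of these roots is a weight only if it involves none or all of them. So $\sC$ is spanned by the all-ones word. We have $\dim\sD=m$ if $2m/d$ is odd, and $\dim\sD=m-1$ otherwise. In the first case $\varepsilon=1-m\neq0$. In the second case $m$ is even, and $\varepsilon=3-m\neq0$. This agrees with \cite{Rom24}.

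\emph{Type $D_{2j+1}$ with $j\geq2$.} For the standard subsystem, every half-sum has last coordinate zero. So it is a weight only if it is an integer vector. For the spin group we get $\dim\sC=j-1$ and $\dim\sD=j$, so $\varepsilon=j-1$. For the special orthogonal group we get $\dim\sC=\dim\sD=j$, so $\varepsilon=j$. Both codes contain all $P_i+P_{i'}$ and have full support. For the adjoint group take $\Psi=\{\pm e_1\pm e_2\}$ instead. It is $2$-closed, because elements of $\ZZ\Psi+2X^*$ have even coordinates after the second. Here $\sC=\{00,11\}$ and $\dim\sD=2$, so $\varepsilon=-1$.

\emph{Type $E_6$.} Take four orthogonal roots in $D_4\subset E_6$. The root lattice has odd index in the weight lattice. So a half-sum of some of these roots is a weight only if it lies in the root lattice. This happens exactly when it involves none or all of them. Hence $\sC=\{0000,1111\}$, $\dim\sD=3$ and $\varepsilon=-1$.

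This completes the proof of Theorem~\ref{thm:CM}.\qed

\end{document}
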